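\documentclass[a4paper]{article}
\usepackage[hmargin=2.6cm,vmargin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Av}{\operatorname{Av}}
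\newcommand{\ex}[1]{\mathrm{e}^{#1}}
\newcommand{\im}{\mathrm{i}}

\title{Ferromagnetic Ground States of the Quantum Double-Exchange Model at Large Spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The double-exchange model, or ferromagnetic Kondo lattice, describes band electrons coupled by Hund's rule to localized quantum spins of size $S$. We prove that its translation invariant ground states are exactly the fully polarized Fermi seas and their mixtures. This holds in every dimension $d\geq2$ and at every filling $0<\rho<1$, for large but finite $S$ and Hund coupling.

The proof controls the interaction between electrons and spin waves on all length scales, with errors proportional to the distance from the ferromagnetic state. An appendix transfers the result to a Hubbard model with finite repulsion.
\end{abstract}

\section{Introduction and Main Result}
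We study electrons which hop on $\Zbb^d$, $d\geq 2$, and interact at every site with a localized spin. In a box $\Lambda_L$ of side $L$ the Hamiltonian is
\[
H_{\Lambda_L} := -\sum_{\langle x,y\rangle\subset\Lambda_L}\sum_{\sigma=\up,\dn}\big(c^*_{x\sigma}c_{y\sigma}+c^*_{y\sigma}c_{x\sigma}\big)+\sum_{x\in\Lambda_L}H_x,\qquad
H_x := J\Big(\frac S2 n_x-\bS_x\cdot\mathbf{s}_x\Big)+Un_{x\up}n_{x\dn}.
\]
Here $c_{x\sigma}$ are fermionic annihilation operators, $n_x=n_{x\up}+n_{x\dn}$ and $\mathbf{s}_x$ are the number and the spin of the electrons at $x$, and $\bS_x$ is a spin-$S$ operator, the core spin. We take $J>0$ and $U\geq0$. The kernel of $H_x$ consists of the empty site and of the singly occupied site with total spin $S+\frac12$. If $P_x$ projects on this kernel, then $H_x\geq JS(1-P_x)$. The case $J=\infty$ is defined by the constraint $P_x=1$.

For a translation invariant state $\omega$ of the infinite system, let $E(\omega)$ be its energy per site. A \emph{ground state at filling $\rho\in(0,1)$} is a minimizer of $E$ among the translation invariant states with $\omega(n_0)=\rho$. Let $\varepsilon(k):=-2\sum_{j=1}^d\cos k_j$, and define the Fermi energy $\mu\in(-2d,2d)$ and the number $E_0<0$ by
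\[
\int_{\varepsilon<\mu}1=\rho,\qquad E_0:=\int_{\varepsilon<\mu}\varepsilon,\qquad\text{where}\quad\int:=\int_{[-\pi,\pi]^d}\frac{\mathrm{d}^dk}{(2\pi)^d}.
\]
For a unit vector $\bn\in\Rbb^3$, the \emph{polarized Fermi sea} $\omega_\bn$ is the state in which all core spins and all electrons point along $\bn$, and the electrons fill the momenta $\{\varepsilon<\mu\}$. It is a saturated ferromagnet and a metal, and $E(\omega_\bn)=E_0$. The question is whether it is a ground state.

\medskip

Zener proposed in 1951 that the motion of the electrons aligns the core spins \cite{Zener}. This mechanism, called double exchange, was developed in \cite{AH,dG} and is the standard explanation of metallic ferromagnetism in the manganites. The Hamiltonian contains no coupling between different core spins, so the order has to come from the kinetic energy.

For classical core spins and $J=\infty$ the argument is short. In that case $c_{x\sigma}=z_{x\sigma}f_x$ with unit spinors $z_x$ and spinless fermions $f_x$. The anticommutation relations then show that the momentum distribution $\nu(k)$, summed over both spin directions, is at most $1$. This spinless Pauli principle gives $E\geq E_0$. For quantum spins the same computation yields only $\nu\leq1+(1-\rho)/(2S+1)$, hence $E\geq E_0-\mathcal{O}(1/S)$, which does not identify the ground state at any finite $S$.

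Quantum effects are usually treated by a Holstein--Primakoff mapping \cite{HP}. At $J=\infty$ it reads
\[
c_{x\up}=f_x\Big[1-\frac{a^*_xa_x}{2S+1}\Big]^{1/2},\qquad c_{x\dn}=\frac{f_xa_x}{\sqrt{2S+1}},
\]
with bosons $a_x$, the spin waves. Formally expanding, one finds free spinless fermions plus the interaction
\begin{equation}\label{eq:quartic}
\frac1{2S+1}\sum_{x,y:\,|x-y|=1}f^*_xf_y\Big(\frac{a^*_xa_x+a^*_ya_y}2-a^*_xa_y\Big).
\end{equation}
Contracting $f^*_xf_y$ in the Fermi sea gives spin waves with positive stiffness \cite{KO}; the next order was computed in \cite{Golosov,SC}. Both the electrons and the spin waves are gapless, however. An error of any fixed size per site, or even per spin wave, exceeds the energy of a sufficiently long spin wave.

\medskip

Rigorous results on metallic ferromagnetism cover special situations. Double exchange is established on the open chain at $J=\infty$, where the electrons cannot pass each other \cite{Kubo}, and the ground state of the Kondo lattice is known for a single electron \cite{STU}. Fr\"ohlich and Ueltschi obtained a macroscopic magnetization in two-band models with a strongly anisotropic Hund coupling \cite{FU}. Li, Lieb and Wu treated multi-orbital models with infinite repulsion in which each electron moves along a line \cite{LLW}. Closest to our problem is the Hubbard model of Tanaka and Tasaki \cite{TT07} (see also \cite{TT16}). There the repulsion and a band gap are sent to infinity, which produces an infinitely strong direct exchange between the localized spins. The recent progress on the Heisenberg ferromagnet \cite{Klippel,OAI} concerns positive temperature, in a model whose ground states are evident. To our knowledge, it has remained open whether isotropic double exchange with quantum spins produces the polarized Fermi sea at positive density in any dimension $d\geq2$.

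\medskip

We prove that it does. The misalignment of neighbouring core spins is measured by
\[
\delta(\omega):=\frac1{4S^2}\sum_{|x|=1}\omega\big(S^2-\bS_0\cdot\bS_x\big)\geq0.
\]
\begin{thm*}
Let $d\geq2$ and $0<\rho<1$. There are $S_0,\Delta_0<\infty$ and $c>0$, depending only on $d$ and $\rho$, such that the following holds for $S\geq S_0$, $JS\geq\Delta_0$ and $U\geq0$. Every translation invariant state with $\omega(n_0)=\rho$ satisfies
\begin{equation}\label{eq:main}
E(\omega)\geq E_0+c\,\delta(\omega)+\frac{JS}2\,\omega(1-P_0).
\end{equation}
The ground states at filling $\rho$ are exactly the mixtures of the polarized Fermi seas $\omega_\bn$. The same is true for $J=\infty$, without the last term in \eqref{eq:main}.
\end{thm*}

The second term of \eqref{eq:main} is the energy of a Heisenberg ferromagnet. So the effective exchange predicted by \eqref{eq:quartic} is a true lower bound, up to a constant factor, and for arbitrary spin configurations. The ground state energy equals $E_0$ exactly, with no correction in $1/S$ or $1/J$.

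\begin{rems}
\begin{enumerate}
\item Consider ground states of $H_{\Lambda_L}$ with $N_L$ electrons, $N_L/L^d\to\rho$. Every limit point of their spatial averages is translation invariant with filling $\rho$, and has $E\leq E_0$ by comparison with a polarized Slater determinant. Hence the energy per site tends to $E_0$, and the spatial average of $\langle\bS_x\cdot\bS_{x+y}\rangle$ tends to $S^2$ for every $y\neq0$. We do not claim that the total spin is maximal in a finite box; this can fail at open-shell fillings \cite{Zang}.
\item By \eqref{eq:main}, the ground states do not change if an antiferromagnetic superexchange $J'\sum_{\langle x,y\rangle}\bS_x\cdot\bS_y$ with $0\leq 2J'S^2<c$ is added.
\item The filling $\rho=1/2$, where the Fermi surface is nested, is included.
\item The proof does not give a realistic value of $S_0$. Some condition on $S$ is expected, since variational calculations find the polarized state unstable at certain fillings for $S=1/2$ \cite{BE}.
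\end{enumerate}
\end{rems}

\section{Proof}
One step of the proof parallels Benedikter's treatment of the first $1/S$ correction for the Heisenberg ferromagnet \cite{Ben}, which builds on \cite{CG,CGS}. One cuts off the number of spin waves, shows that the cutoff is cheap, evaluates the quartic interaction by a Wick contraction in a quasifree state, and bounds the rest by Cauchy--Schwarz. We do this in Lemma~\ref{lem:II}, the quasifree state being the Fermi sea. Two differences arise. As we want a lower bound, the contraction must be justified for an arbitrary state. Moreover, every error must vanish on all the states $\omega_\bn$. We therefore count spin waves through the total spin, as in \cite{CGS}, and let a part of the core spins serve as the quantization axis. The argument is carried out on each of a sequence of shells around the Fermi surface, a decomposition familiar from \cite{BG,FT}.

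\medskip

Until further notice $S\geq2$, and $\omega$ is a translation invariant state of \emph{any} filling with $\omega(P_0)=1$. We write $\delta=\delta(\omega)$.\footnote{Constants $c,C>0$ may depend on $d$ and $\rho$. They never depend on $S$, on $\omega$, or on the scale $r$ introduced below.}

\medskip

\emph{Qubits.} We realize each core spin as the symmetric subspace of $2S$ spins $\frac12$, called qubits, and regard $\omega$ as a state of the electrons and the qubits. Let $\psi\in\mathcal{H}$ be its GNS vector. The qubit $i$ sits at the site $x_i$ and has matrix units $m^i_{\alpha\beta}=|\alpha\rangle\langle\beta|$. Let $\tau_{ij}$ exchange two qubits, and put $p_{ij}:=1-\tau_{ij}\geq0$ and $p_{ii}:=0$. For distinct $i,j,k$,
\begin{equation}\label{eq:three}
\begin{gathered}
p_{ij}^2=2p_{ij},\qquad p_{ik}\tau_{ij}=p_{ik}p_{jk},\qquad p_{ij}\tau_{jk}p_{ij}=p_{ij},\\
p_{ik}p_{jk}+p_{jk}p_{ik}=p_{ik}+p_{jk}-p_{ij},\qquad \|p_{ik}\Psi\|\leq\|p_{ij}\Psi\|+\|p_{jk}\Psi\|.
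\end{gathered}
\end{equation}
Indeed, all the $p$'s vanish on total spin $\frac32$. On the multiplicity space of total spin $\frac12$ we have $p_{ij}=|1_i-1_j\rangle\langle1_i-1_j|$, with $1_i,1_j,1_k$ the standard basis of $\Cbb^3$. It follows that, for real $\phi_i$ indexed by qubits $i\neq v$,
\begin{equation}\label{eq:square}
\Big(\sum_i\phi_ip_{iv}\Big)^2=\Big(\sum_j\phi_j\Big)\sum_i\phi_ip_{iv}-\frac12\sum_{i,j}\phi_i\phi_jp_{ij}+\sum_i\phi_i^2p_{iv}.
\end{equation}
In particular an average $\bar p=\Av_ip_{iv}$ over $N$ qubits satisfies
\begin{equation}\label{eq:pbar}
\bar p^{\,2}\leq(1+N^{-1})\,\bar p,\qquad 0\leq\bar p\leq1+N^{-1}.
\end{equation}
Define $h$ by $h(x_i-x_j):=\omega(p_{ij})$. Then $h(0)=0$, and $h(x)=\omega(S^2-\bS_0\cdot\bS_x)/(2S^2)$ for $x\neq0$. The triangle inequality in \eqref{eq:three} gives
\begin{equation}\label{eq:h}
h(x)\leq|x|^2\delta.
\end{equation}

\emph{Electrons.} For $g\in\ell^2(\Zbb^d)$ let $c_\sigma(g)=\sum_x\overline{g(x)}c_{x\sigma}$ and
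\[
c(g)\Psi:=\sum_\sigma|\sigma\rangle\otimes c_\sigma(g)\Psi\in\Cbb^2\otimes\mathcal{H},\qquad c_x:=c(1_x).
\]
The new factor $\Cbb^2$ holds the spin of the removed electron. We treat it as one more qubit, named $e$. The constraint $\omega(P_x)=1$ implies the first of the relations
\begin{equation}\label{eq:hund}
p_{ei}c_x\psi=0\quad\text{if }x_i=x,\qquad\|p_{ev}c_x\psi\|^2\leq4|x-x_v|^2\delta\quad\text{for every core qubit }v,
\end{equation}
and the second follows from it by \eqref{eq:three} and \eqref{eq:h}. For a Hilbert--Schmidt operator $Q$ on $\ell^2(\Zbb^d)$ we write $Q\bc\Psi:=(c(Q^*1_x)\Psi)_x$, so that $\|Q\bc\Psi\|^2\leq2\|Q\|^2_{\mathrm{HS}}\|\Psi\|^2$.

Functions of $k$ are identified with convolution operators. The momentum distribution $0\leq\nu\leq2$ is defined by $\|c(g)\psi\|^2=\int\nu|\hat g|^2$. With $\xi:=\varepsilon-\mu=\xi_+-\xi_-$, the excess energy is
\begin{equation}\label{eq:K}
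K:=E(\omega)-\mu\,\omega(n_0)-(E_0-\mu\rho)=K_++\int\xi_-(1-\nu),\qquad K_+:=\int\xi_+\nu\geq0.
\end{equation}
The density of states of the square lattice is bounded apart from one logarithmic singularity. Integrating over $k_1,k_2$ first, we get
\begin{equation}\label{eq:dos}
\int(1+t^2\xi^2)^{-1}\leq Ct^{-1}\log(2t)\qquad(t\geq1).
\end{equation}

\emph{Shells.} Fix $0\leq\vartheta\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\Zbb}\vartheta(2^jt)^2=1$ for $t>0$. Let $\xi_*:=\max\xi_-=2d+\mu$. For $r\in\{1,2,4,\dots\}$ put $\vartheta_r:=\vartheta(r\xi_-/\xi_*)$, so that $\sum_r\vartheta_r^2=1$ on $\{\xi<0\}$. Set
\begin{equation}\label{eq:F}
F_r:=\frac1r\int\vartheta_r^2(1-\nu),\qquad\Kc:=\delta+K_++\sum_r|F_r|<\infty.
\end{equation}
All errors will be small multiples of $\Kc$. In Section~\ref{sec:pauli} we show that the spinless Pauli principle holds on each shell up to such errors. In Section~\ref{sec:stiff} we show that the electronic terms in $\Kc$ dominate $\delta$.

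\subsection{Bounding the Violation of the Pauli Principle}\label{sec:pauli}
Fix $r$. We call an operator $A$ on $\ell^2(\Zbb^d)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
0\leq A\leq C(1+r^2\xi^2)^{-1},\qquad A(x,x)\leq C_n(1+|x|/r)^{-n}\quad\text{for all }n.
\end{equation}
Write $A=\sum_g|g\rangle\langle g|$, where the sum may also be an integral. Sums over $g$ of quadratic expressions depend only on $A$.

For a core qubit $v$ let $I^v(g):=\sum_\sigma c^*_\sigma(g)\,m^v_{\up\sigma}$. This operator creates an electron with the spin of $v$. The anticommutation relations give
\begin{equation}\label{eq:II}
I^v(g)^*I^v(g')=\langle g,g'\rangle-c(g')^*\tau_{ev}\,c(g),
\end{equation}
and therefore
\begin{equation}\label{eq:split}
\int(1-\nu)|\hat g|^2=\|I^v(g)\psi\|^2-\tfrac12\|p_{ev}c(g)\psi\|^2.
\end{equation}
We sum over $g$ and average over a set of qubits $v$ specified below:
\[
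\tr A(1-\nu)=\Av_v\sum_g\|I^v(g)\psi\|^2-\frac12\Av_v\sum_g\|p_{ev}c(g)\psi\|^2=:\mathrm{I}-\mathrm{II}.
\]
Term I counts holes parallel to $v$, and Term II counts electrons antiparallel to $v$.

\medskip

We first show that electrons near the Fermi surface are aligned with the core spins of a whole block. For a dyadic cube $B\subset\Zbb^d$, let $B^\circ$ be the set of its points whose neighbours all lie in $B$. Define
\[
G_B:=\big(1+r^2\,1_B\,\xi\,1_{B^\circ}\,\xi\,1_B\big)^{-1}\quad\text{on }\ell^2(B).
\]
Subdividing a cube only removes interior points, and inversion reverses operator inequalities. Thus, for a partition of a cube $B'$, respectively of $\Zbb^d$, into cubes $B$,
\begin{equation}\label{eq:bracket}
G_{B'}\leq\bigoplus_BG_B,\qquad\text{respectively}\qquad\bigoplus_BG_B^{-1}\leq1+r^2\xi^2\quad\text{and}\quad A\leq C\bigoplus_BG_B.
\end{equation}

\begin{lem}[Alignment in a block]\label{lem:align}
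If $B$ has side $\ell\leq r$ and $x_i\in B$, then $\|p_{ei}G_B^{1/2}\bc\psi\|^2\leq C\ell^{d+1}\log(\ell)\,\delta$.
\end{lem}
\begin{proof}
Let $\xi_{\mathrm{per}}$ be the periodic version of $\xi$ on $B$. Then $1_B\xi1_{B^\circ}\xi1_B$ differs from $\xi_{\mathrm{per}}^2$ by an operator of rank at most $2d\ell^{d-1}$. Since $r\geq\ell$, and since $\ell\xi$ varies by at most $C$ on a momentum cell of side $2\pi/\ell$, \eqref{eq:dos} gives
\[
\tr G_B\leq2d\ell^{d-1}+\tr(1+\ell^2\xi_{\mathrm{per}}^2)^{-1}\leq C\ell^{d-1}\log(2\ell).
\]
Let $y_\ell$ be the supremum of $\ell^{-d/2}\|p_{ei}G_B^{1/2}\bc\psi\|$ over $B$ of side $\ell$ and $x_i\in B$. By \eqref{eq:hund}, $y_1=0$. Let $B'$ have side $2\ell\leq r$, let $x_j\in B'$, and pick a qubit $i_B$ in each of the $2^d$ subcubes $B$. By \eqref{eq:bracket} and \eqref{eq:three},
\[
\|p_{ej}G_{B'}^{1/2}\bc\psi\|^2\leq\sum_B\Big(\|p_{ei_B}G_B^{1/2}\bc\psi\|+\|G_B^{1/2}\bc\,p_{i_Bj}\psi\|\Big)^2.
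\]
The square of the last norm is at most $C\ell^2\delta\tr G_B$. Hence $y_{2\ell}\leq y_\ell+C(\ell\log(2\ell)\,\delta)^{1/2}$, and we sum over the dyadic scales.
\end{proof}

\emph{Choice of the parameters.} Let $\lambda:=(Sr)^\gamma$, with $\gamma\in(0,1]$ to be fixed in a moment. Let $\ell\geq1$ be the smallest power of $2$ with $\ell\geq r\lambda^{-2d-6}$. Then $\ell\leq r$, and either $\ell=1$ or $\ell<2r\lambda^{-2d-6}$. From now on $B$ runs over the dyadic cubes of side $\ell$ which meet $\{|x|\leq\lambda r\}$. Let $M$ be their number, $\Lambda$ their union, $B_0$ the one containing the origin, and $g_B:=1_Bg$. Let $\Gamma$ be the smallest power of $2$ with $\Gamma\geq M\lambda^{2d+8}$.

At each site we select three disjoint groups of $\lfloor2S/3\rfloor$ qubits. Each group then has $N:=\lfloor2S/3\rfloor\ell^d$ qubits in a block. We use the following averages:
\begin{itemize}
\item $\Av_{i\in B}$ runs over the first group in $B$;
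\item $\Av_v$ runs over the second group in $B_0$;
\item $\Av_w$ runs over the third group in $B_0$.
\end{itemize}

Put $\Uc:=r^{d+1}\Kc$, and call a quantity \emph{negligible} if it is at most $C\lambda^{-d-5}\Uc$. Up to constants, $M$ and $\Gamma$ are bounded by powers of $\lambda$ with exponents depending only on $d$. Since $d\geq2$, we also have $r/N\leq C\lambda^{d(2d+6)-1/\gamma}$. We can therefore fix $\gamma=\gamma(d)$ so small that
\begin{equation}\label{eq:gamma}
M^2\,\Gamma^{d+3}\,\frac rN\,\Uc\quad\text{is negligible.}
\end{equation}
Note that $\log(2\Gamma r)\leq C\lambda$ and $r\leq\lambda^{1/\gamma}$. By \eqref{eq:h}, $h(x-y)\leq\bar h:=C\lambda^2r^2\delta$ for $x,y\in\Lambda$. Using \eqref{eq:dos} inside $\Lambda$ and the decay \eqref{eq:adm} outside, we get $\tr A\leq C\lambda^{d+1}r^{d-1}$. Together with Lemma~\ref{lem:align} this gives
\begin{equation}\label{eq:sizes}
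\bar h\tr A\leq C\lambda^{d+3}\Uc,\qquad\Mc:=\sum_B\Av_{i\in B}\|p_{ei}G_B^{1/2}\bc\psi\|^2\quad\text{is negligible.}
\end{equation}
The geometric mean of $\lambda^{d+3}\Uc$ and a negligible quantity is at most $C\lambda^{-1}\Uc$. This is the accuracy we aim for.

Finally, define
\[
W_B:=\Av_{i\in B}\,p_{iv},\qquad T^v(g):=I^v(g)-\sum_BI^v(g_B)W_B,\qquad\theta:=\Av_v\sum_{g,B}\|g_B\|^2\,\omega(W_B)\leq\bar h\tr A.
\]
The operator $W_B$ depends on $v$ and measures the tilt of the block $B$ against $v$. We will see that the tilt contributes $\theta$ to both terms.

\medskip

\emph{Term I.} We complete a square.
\begin{lem}\label{lem:I}
We have $\mathrm{I}\geq\theta+\Av_v\sum_g\|T^v(g)\psi\|^2-C\lambda^{-1}\Uc$.
\end{lem}
\begin{proof}
Let $\Phi:=\sum_BI^v(g_B)W_B\psi$. Then
\begin{equation}\label{eq:compl}
\|I^v(g)\psi\|^2=\|T^v(g)\psi\|^2+2\operatorname{Re}\langle\Phi,I^v(g)\psi\rangle-\|\Phi\|^2.
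\end{equation}
By \eqref{eq:II} and $p_{iv}\tau_{ev}=p_{iv}p_{ei}$,
\[
\langle\Phi,I^v(g)\psi\rangle=\sum_B\|g_B\|^2\omega(W_B)-\sum_B\Av_{i\in B}\big\langle c(g)p_{iv}\psi,\,p_{ei}c(g_B)\psi\big\rangle.
\]
Summed over $g$, the last inner product becomes $\langle G_B^{-1/2}1_BA\,\bc\,p_{iv}\psi,\,p_{ei}G_B^{1/2}\bc\psi\rangle$. By \eqref{eq:bracket} and \eqref{eq:adm},
\[
\sum_B\|G_B^{-1/2}1_BA\|_{\mathrm{HS}}^2\leq\tr A(1+r^2\xi^2)A\leq C\tr A.
\]
So Cauchy--Schwarz gives
\begin{equation}\label{eq:cross}
\Big|\Av_v\sum_g\langle\Phi,I^v(g)\psi\rangle-\theta\Big|\leq C(\bar h\tr A)^{1/2}\Mc^{1/2}\leq C\lambda^{-1}\Uc.
\end{equation}
Again by \eqref{eq:II},
\[
\|\Phi\|^2=\sum_B\|g_B\|^2\omega(W_B^2)-\sum_{B,B'}\Av_{i\in B}\Av_{j\in B'}\big\langle c(g_{B'})\psi,\,p_{iv}\tau_{ev}p_{jv}\,c(g_B)\psi\big\rangle.
\]
For $i\neq j$ we have $p_{iv}\tau_{ev}p_{jv}=p_{iv}p_{ej}\tau_{ev}=p_{ej}\tau_{ev}p_{ei}$. For $i=j$ we have $p_{iv}\tau_{ev}p_{iv}=p_{iv}\geq0=p_{ei}\tau_{ev}p_{ei}-p_{ei}$. Thus the double sum is at least
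\[
\langle R(g),\tau_{ev}R(g)\rangle-\frac1{2N}\sum_B\Av_{i\in B}\|p_{ei}c(g_B)\psi\|^2,\qquad R(g):=\sum_B\Av_{i\in B}\,p_{ei}c(g_B)\psi.
\]
The last inequality in \eqref{eq:bracket} shows that
\begin{equation}\label{eq:R}
\sum_g\|R(g)\|^2+\sum_{g,B}\Av_{i\in B}\|p_{ei}c(g_B)\psi\|^2\leq C\Mc.
\end{equation}
With \eqref{eq:pbar} we obtain $\Av_v\sum_g\|\Phi\|^2\leq(1+N^{-1})\theta+C\Mc$. Here $\theta/N$ is negligible by \eqref{eq:gamma}. Inserting this and \eqref{eq:cross} into \eqref{eq:compl} proves the lemma.
\end{proof}

\emph{Term II.} This term contains the counterpart of the quartic interaction \eqref{eq:quartic}. We need its size with the sharp constant.
\begin{lem}\label{lem:II}
We have $\mathrm{II}\leq\theta+C\lambda^{-1}\Uc$.
\end{lem}
\begin{proof}
\emph{Step 1: Reduction to a quartic operator.} Since $1=p_{ei}+\tau_{ei}$ and $p_{ev}\tau_{ei}=p_{ev}p_{iv}$,
\[
p_{ev}c(g)\psi=p_{ev}c(1_{\Lambda^c}g)\psi+p_{ev}R(g)+\sqrt2\,Y(g)\psi,\qquad Y(g):=\frac1{\sqrt2}\,p_{ev}\sum_Bc(g_B)W_B.
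\]
The squared norms of the first two vectors are negligible after summation over $g$. For the second this is \eqref{eq:R}. For the first, Minkowski's inequality and \eqref{eq:hund} give the bound
\[
4\delta\Big(\sum_{x\notin\Lambda}A(x,x)^{1/2}|x-x_v|\Big)^2\leq C_n\,r^{2d+2}\lambda^{-n}\delta\quad\text{for all }n.
\]
Define
\[
\Yc:=\Av_v\sum_gY(g)^*Y(g),\qquad\Wc:=\Av_v\sum_{g,B}\|g_B\|^2W_B^2.
\]
By \eqref{eq:pbar}, $\omega(\Wc)\leq(1+N^{-1})\theta$. So it suffices to prove
\begin{equation}\label{eq:goal}
\omega(\Yc)\leq\omega(\Wc)+C\lambda^{-1}\Uc.
\end{equation}
We separate the electrons from the qubits by writing
\begin{equation}\label{eq:V}
Y(g)=\sum_{B,\sigma}V_{B\sigma}\,c_\sigma(g_B),\qquad V_{B\sigma}\Psi:=\frac1{\sqrt2}\,p_{ev}\big(|\sigma\rangle\otimes W_B\Psi\big),\qquad\sum_\sigma V_{B\sigma}^*V_{B\sigma}=W_B^2.
\end{equation}
Cauchy--Schwarz gives the rough bound $\Yc\leq CM\Wc$.

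\medskip

\emph{Step 2: Cutting off the number of spin waves.} Let $\Qc$ consist of the first group in $\Lambda$ and the second group in $B_0$, so that $|\Qc|=(M+1)N$. Write the total spin of these qubits as $|\Qc|/2-D$. The integer valued operator $D$ is the number of spin waves. The Casimir operator $\sum_{\{i,j\}\subset\Qc}p_{ij}=D(|\Qc|+1-D)$ lies between $|\Qc|D/2$ and $|\Qc|D$. Hence
\begin{equation}\label{eq:D}
\omega(D)\leq CMN\bar h,\qquad\Av_vW_B^2\leq2\Av_vW_B\leq CMD/N.
\end{equation}
The operator $D$ commutes with the electron operators and with every $W_B$. An operator on the single qubit $v$ changes $D$ by at most $1$, and therefore so does $\Yc$. The vectors $\psi_t:=1(D=t)\psi$ satisfy
\[
\sum_t\langle\psi_t,\Yc\psi_t\rangle\leq CM\omega(\Wc)\leq CM\bar h\tr A.
\]
Since $\Yc\geq0$, there is an integer $t\in[\Gamma,2\Gamma)$ with $|\langle\psi_t,\Yc\psi_{t+1}\rangle|\leq CM\Gamma^{-1}\bar h\tr A$. This is negligible by the choice of $\Gamma$. With $\chi:=1(D\leq t)$ and $\chi^\perp:=1-\chi$ we conclude that
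\begin{equation}\label{eq:cut}
\omega(\Yc)\leq\omega(\chi\Yc\chi)+\omega(\chi^\perp\Yc\chi^\perp)+\text{negligible},\qquad\omega(\chi^\perp)\leq CMN\bar h/\Gamma.
\end{equation}

\emph{Step 3: Many spin waves.} Here the core spins may be treated as classical. Consider operators $Z=\sum_{B,\sigma}z_{B\sigma}c_\sigma(g_B)$, where each $z_{B\sigma}$ is the average $\Av_{i\in B}$ of a one-qubit matrix of norm at most $C$. Such averages commute for different blocks, and have commutators $\mathcal{O}(1/N)$ within a block. So any two such operators satisfy, in operator norm,
\begin{equation}\label{eq:anti}
Z'^*Z+ZZ'^*=\sum_{B,\sigma}\|g_B\|^2z'^*_{B\sigma}z_{B\sigma}+\mathcal{O}(\|g\|^2/N),\qquad\text{and in particular}\quad\|Z\|\leq C\|g\|.
\end{equation}
We have $p_{ev}=|\varsigma\rangle\langle\varsigma|$ with $\varsigma=|{\up\dn}\rangle-|{\dn\up}\rangle$. The operators $Z_\beta:=\langle\varsigma|_{ev}\sum_Bc(g_B)W_B|\beta\rangle_v$ are of the above form and do not depend on $v$. With $\bar m_{\alpha\beta}:=\Av_vm^v_{\alpha\beta}$, which commutes with them, \eqref{eq:anti} and \eqref{eq:V} give
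\[
\Av_vY(g)^*Y(g)=\sum_{\alpha,\beta}\bar m_{\alpha\beta}Z_\alpha^*Z_\beta=\sum_B\|g_B\|^2\Av_vW_B^2-\sum_{\alpha,\beta}Z_\beta\,\bar m_{\alpha\beta}\,Z_\alpha^*+\mathcal{O}(\|g\|^2/N).
\]
The matrix with $(\beta,\alpha)$ entry $\bar m_{\alpha\beta}$ is the average of the exchange operators between $v$ and an auxiliary qubit. By \eqref{eq:pbar} it is bounded below by $-1/N$. Thus $\Yc\leq\Wc+CN^{-1}\tr A$, and by \eqref{eq:cut}
\begin{equation}\label{eq:many}
\omega(\chi^\perp\Yc\chi^\perp)\leq\omega(\chi^\perp\Wc)+\text{negligible}.
\end{equation}

\emph{Step 4: Few spin waves.} Here the electrons may be treated as a Fermi sea. By \eqref{eq:V} and \eqref{eq:D}, for vectors $\Psi_{B\sigma}$ which do not depend on $v$,
\begin{equation}\label{eq:small}
\Av_v\|V_{B'\sigma'}\chi\Psi_{B\sigma}\|^2\leq\frac{CM\Gamma}N\|\Psi_{B\sigma}\|^2,\qquad\Av_v\Big\|\sum_{B,\sigma}V_{B\sigma}\chi\Psi_{B\sigma}\Big\|^2\leq\frac{CM^2\Gamma}N\sum_{B,\sigma}\|\Psi_{B\sigma}\|^2.
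\end{equation}
Put $s:=\Gamma r$. By \eqref{eq:gamma},
\begin{equation}\label{eq:neg}
M^2\Gamma N^{-1}s^{d+2}\Kc\quad\text{is negligible.}
\end{equation}
Let $\Pi_+:=1(\xi\geq1/s)$, $\Pi_-:=(\sum_{r'\leq s}\vartheta_{r'}^2)^{1/2}$ and $\Pi_0:=1-\Pi_+-\Pi_-$. The function $\Pi_0$ takes values in $[0,1]$ and is supported in $\{|\xi|\leq C/s\}$. The function $\Pi_-$ equals $\vartheta_s$ where $s\xi_-\leq\xi_*$, and $1$ elsewhere. Since $\vartheta=1$ near $1$, it is smooth, with $|\partial^\alpha\Pi_-|\leq C_\alpha s^{|\alpha|}$.

In $Y(g)\chi\psi=\sum_{B,\sigma}V_{B\sigma}\chi\,c_\sigma(g_B)\psi$ we split $g_B=\Pi_+g_B+\Pi_0g_B+\Pi_-g_B$. We estimate $\Av_v\sum_g\|\cdot\|^2$ for each of the three resulting vectors, using $\sum_g|g_B\rangle\langle g_B|\leq C1_B$.

For $\Pi_+$, \eqref{eq:small} gives the bound $CM^2\Gamma N^{-1}|\Lambda|\,sK_+$, which is negligible by \eqref{eq:neg}. For $\Pi_0$ we use $\|c_\sigma(f)\|=\|f\|$ and \eqref{eq:dos}. This gives $CM\bar h|\Lambda|s^{-1}\log(2s)\leq CM\Gamma^{-1}\lambda^{d+3}\Uc$, again negligible.

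It remains to treat $f_B:=\Pi_-g_B$. We claim that, for $w$ in the third group in $B_0$,
\begin{equation}\label{eq:sea}
\sum_{y\in\Lambda}\|p_{ew}c(\Pi_-1_y)\psi\|^2+\sum_{y\in\Lambda}\|I^w(\Pi_-1_y)\psi\|^2\leq Cs^{d+2}\Kc.
\end{equation}
Since $\Lambda\subset\{|x|\leq Cs\}$, the Leibniz rule shows that $1_\Lambda\Pi_-(1+|x|^2/s^2)^d$ has norm at most $C$ on $\ell^2(\Zbb^d)$. By \eqref{eq:hund}, the first sum is thus at most $C\delta\sum_x(1+|x|^2/s^2)^{-2d}|x-x_w|^2\leq Cs^{d+2}\delta$. By \eqref{eq:split}, the second sum equals half of the first plus $|\Lambda|\sum_{r'\leq s}r'F_{r'}$. This proves \eqref{eq:sea}.

Let $\tilde m_{\alpha\beta}:=\Av_wm^w_{\alpha\beta}$ and $\tilde c_\sigma(f):=\sum_\alpha\tilde m_{\alpha\sigma}c_\alpha(f)$. These operators commute with $V_{B\sigma}$ and $\chi$, and
\begin{equation}\label{eq:tilde}
c(f)-\tilde c(f)=\Av_w\,p_{ew}c(f),\qquad\tilde c_\sigma(f)^*=\Av_w\,m^w_{\sigma\up}I^w(f).
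\end{equation}
By \eqref{eq:small}--\eqref{eq:tilde}, replacing $c_\sigma(f_B)$ by $\tilde c_\sigma(f_B)$ changes our vector by one for which $\Av_v\sum_g\|\cdot\|^2$ is negligible. Now we perform the Wick contraction,
\[
\tilde c_{\sigma'}(f_{B'})^*\,\tilde c_\sigma(f_B)=\langle f_B,f_{B'}\rangle\sum_\alpha\tilde m_{\alpha\sigma'}^*\tilde m_{\alpha\sigma}-\tilde c_\sigma(f_B)\,\tilde c_{\sigma'}(f_{B'})^*+\mathcal{O}\big(\|g_B\|\|g_{B'}\|/N\big).
\]
With $\varphi_{B\sigma}:=V_{B\sigma}\chi\psi$ it yields
\begin{equation}\label{eq:wick}
\begin{split}
\Big\|\sum_{B,\sigma}\tilde c_\sigma(f_B)\varphi_{B\sigma}\Big\|^2&\leq\sum_\alpha\Big\|\sum_{B,\sigma}\overline{f_B}\otimes\tilde m_{\alpha\sigma}\varphi_{B\sigma}\Big\|^2\\
&\quad+\sum_{B,\sigma,B',\sigma'}\big\|V_{B'\sigma'}\chi\,\tilde c_\sigma(f_B)^*\psi\big\|^2+\frac{CM\bar h}N\|g\|^2.
\end{split}
\end{equation}
After applying $\Av_v\sum_g$, the second line is negligible by \eqref{eq:small}--\eqref{eq:tilde} and \eqref{eq:gamma}. In the first line we use that $\|\Pi_-\|\leq1$ and that the $g_B$ have disjoint supports. After a unitary change of basis in its indices, the matrix $(\tilde m_{\alpha\sigma})$ is an average $\bar p$ as in \eqref{eq:pbar}, so its norm is at most $1+1/N$. By \eqref{eq:V}, the first line of the bound is therefore at most
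\[
(1+N^{-1})^2\sum_B\|g_B\|^2\|W_B\chi\psi\|^2.
\]
Adding up the pieces with the triangle inequality, we find $\omega(\chi\Yc\chi)\leq\omega(\chi\Wc)+C\lambda^{-1}\Uc$. Together with \eqref{eq:cut} and \eqref{eq:many} this is \eqref{eq:goal}.
\end{proof}

In the difference $\mathrm{I}-\mathrm{II}$ the tilt $\theta$ cancels, which leaves the following estimate.

\begin{prp}[Approximate Pauli principle]\label{prp:pauli}
For every admissible $A$,
\begin{equation}\label{eq:pauliA}
\tr A(1-\nu)\geq\Av_v\sum_g\|T^v(g)\psi\|^2-C(Sr)^{-\gamma}r^{d+1}\Kc.
\end{equation}
In particular, let $u(k)$ be real and supported in $\{|\xi|\leq C/r\}$, with $|\partial^\alpha u|\leq C_\alpha r^{|\alpha|}$ for all $\alpha$. Then
\begin{equation}\label{eq:pauliu}
\frac1r\int u^2(1-\nu)\geq-C(Sr)^{-\gamma}\Kc.
\end{equation}
\end{prp}
\begin{proof}
Lemmas~\ref{lem:I} and~\ref{lem:II} give \eqref{eq:pauliA}. For \eqref{eq:pauliu} take $A=u\,1_{[0,r)^d}\,u$, with the indicator in position space. Then $A\leq u^2$. By Plancherel the kernel of $u$ satisfies $\sum_x|x|^{2n}|\check u(x)|^2\leq C_nr^{2n}$, so $A$ is admissible. Finally, $\tr A(1-\nu)=r^d\int u^2(1-\nu)$.
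\end{proof}

\subsection{Extracting the Spin Stiffness}\label{sec:stiff}
A spin wave of momentum $q$ smears the Fermi surface over a distance $|q|$. We turn this observation into an inequality, using the positive term in \eqref{eq:pauliA}.

\begin{prp}[Stiffness]\label{prp:stiff}
We have $\delta\leq C\big(K_++\sum_r|F_r|\big)+CS^{-\gamma}\Kc$.
\end{prp}
\begin{proof}
The function $x\mapsto\omega(\bS_0\cdot\bS_x)$ is positive definite. By Bochner's theorem, $-h$ is therefore the Fourier transform of a finite signed measure $\Sc$ on the torus. We have
\[
\Sc(|\hat\phi|^2)=-\sum_{x,y}\overline{\phi(x)}\phi(y)h(x-y),\qquad\Sc(2d+\varepsilon)=2\delta.
\]
For rapidly decaying $\phi$ let $X^v(\phi):=\lfloor2S/3\rfloor^{-1}\sum_i\phi(x_i)p_{iv}$, where $i$ runs over the first group at all sites. If $\sum_x\phi(x)=0$, then \eqref{eq:square}, applied to the real and imaginary parts of $\phi$, gives
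\begin{equation}\label{eq:X}
\|X^v(\phi)\psi\|^2+\|X^v(\bar\phi)\psi\|^2=\Sc(|\hat\phi|^2)+\frac2{\lfloor2S/3\rfloor}\sum_x|\phi(x)|^2h(x-x_v).
\end{equation}
So the left side bounds $\Sc(|\hat\phi|^2)$ from above. Taking $x_v=0$ and using \eqref{eq:h}, we also see that $\Sc$ is almost positive:
\begin{equation}\label{eq:almostpos}
\Sc(|\hat\phi|^2)\geq-\frac{C\delta}S\int|\nabla\hat\phi|^2\qquad\text{if }\hat\phi(0)=0.
\end{equation}

\emph{One scale.} Fix a real Schwartz function $\eta$ on $\Rbb^d$ with $\|\eta\|_2=1$, whose Fourier transform is supported in a small ball around $0$. Let $q\in[-\pi,\pi]^d$ with $\frac12\pi\sqrt d\leq r|q|\leq\pi\sqrt d$, and set
\[
g_k(x):=r^{-d/2}\eta(x/r)\ex{\im k\cdot x},\qquad\phi(x)=\phi_{r,q}(x):=\overline{g_{k+q}(x)}\,g_k(x)=r^{-d}\eta(x/r)^2\ex{-\im q\cdot x}.
\]
Then $\|g_k\|=1$. Let $k$ lie in the set $\Omega_q$ of Lemma~\ref{lem:geom} below. If the ball is small enough, $\hat g_k$ is supported in $\{c/r\leq-\xi\leq C/r\}$ and $\hat g_{k+q}$ in $\{c/r\leq\xi\leq C/r\}$. In particular $\sum_x\phi(x)=\langle g_{k+q},g_k\rangle=0$, and so
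\[
c_\sigma(g_{k+q})\,T^v(g_k)+T^v(g_k)\,c_\sigma(g_{k+q})=-m^v_{\up\sigma}X^v(\tilde\phi).
\]
Here $\tilde\phi$ equals the mean of $\phi$ on each block $B$ and vanishes outside $\Lambda$. Applying \eqref{eq:anti} to the matrix elements of $T^v(g_k)^*$ in the qubit $v$, we see that $\|T^v(g_k)\|\leq C$. On $\Lambda$ we have $|\phi-\tilde\phi|\leq C(\ell-1)r^{-d-1}$, and outside $\Lambda$ the function $\phi$ decays rapidly. Thus
\[
\|X^v(\phi-\tilde\phi)\psi\|\leq\sum_x|\phi(x)-\tilde\phi(x)|\,(2h(x-x_v))^{1/2}\leq C\lambda^{-1}r\delta^{1/2}.
\]
Altogether,
\begin{equation}\label{eq:pair}
\|X^v(\phi)\psi\|^2\leq C\|T^v(g_k)\psi\|^2+C\|c(g_{k+q})\psi\|^2+C\lambda^{-2}r^2\delta.
\end{equation}

The operator $A:=r^d\int_{k\in\Omega_q}|g_k\rangle\langle g_k|=\eta(\cdot/r)\,1_{\Omega_q}\,\eta(\cdot/r)$ has norm at most $C$, and its range consists of functions with momenta in $\{|\xi|\leq C/r\}$. Its diagonal is at most $\eta(x/r)^2$, so it is admissible. Moreover $\tr A(1-\nu)=r^d\int b(1-\nu)$, where $b:=\int_{k\in\Omega_q}|\hat g_k|^2$ satisfies $0\leq b\leq1$ and $|\partial^\alpha b|\leq C_\alpha r^{|\alpha|}$.

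The support of $b$ meets that of $\vartheta_{r'}$ only if $c\leq r'/r\leq C$, which we abbreviate by $r'\sim r$. Write $b=\sum_{r'\sim r}\big(2\vartheta_{r'}^2-(2-b)\vartheta_{r'}^2\big)$ and apply \eqref{eq:pauliu} to $u=\vartheta_{r'}\sqrt{2-b}$. This gives
\[
\frac1r\int b(1-\nu)\leq C\sum_{r'\sim r}|F_{r'}|+C(Sr)^{-\gamma}\Kc.
\]
Now integrate \eqref{eq:pair} over $\Omega_q$, which has measure between $c/r$ and $C/r$, average over $v$, and use \eqref{eq:pauliA}. The same can be done for $\bar\phi=\phi_{r,-q}$. By \eqref{eq:X} we obtain
\begin{equation}\label{eq:onescale}
r^{-2}\Sc(|\hat\phi_{r,q}|^2)\leq C\sum_{r'\sim r}|F_{r'}|+C\int_{c/r\leq\xi\leq C/r}\xi\nu+C(Sr)^{-\gamma}\Kc.
\end{equation}

\emph{Summing the scales.} The function $\hat\phi_{r,q}$ equals $1$ at $-q$, has gradient at most $Cr$, and is supported within distance $|q|/2$ of $-q$. Hence we can choose, for each $r$, a bounded number of momenta $q$ such that the uniformly convergent series
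\[
\Theta:=\sum_{r,q}r^{-2}|\hat\phi_{r,q}|^2\qquad\text{satisfies}\qquad\Theta\geq2c_1(2d+\varepsilon),\quad|\nabla\Theta(k)|\leq C|k|,
\]
with some $c_1>0$. By \eqref{eq:onescale}, $\Sc(\Theta)\leq C(K_++\sum_r|F_r|)+CS^{-\gamma}\Kc$.

The function $\zeta:=(1-c_1(2d+\varepsilon)/\Theta)^{1/2}$ is smooth away from $0$, with $|\nabla\zeta(k)|\leq C/|k|$. Therefore $\int|\nabla(\zeta\hat\phi_{r,q})|^2\leq Cr^{2-d}$, and \eqref{eq:almostpos} gives
\[
\Sc(\Theta)-2c_1\delta=\sum_{r,q}r^{-2}\Sc(|\zeta\hat\phi_{r,q}|^2)\geq-C\delta/S.
\]
Since $\delta/S\leq S^{-\gamma}\Kc$, the proposition follows.
\end{proof}

We still owe the following fact about the Fermi sea.

\begin{lem}\label{lem:geom}
There is $c>0$ such that for all $q\in[-\pi,\pi]^d\setminus\{0\}$ the set
\[
\Omega_q:=\{k:\ \xi(k)\leq-c|q|,\ \xi(k+q)\geq c|q|\}
\]
has measure at least $c|q|$. Its measure is at most $C|q|$, and $|\xi(k)|+|\xi(k+q)|\leq C|q|$ on $\Omega_q$.
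\end{lem}
\begin{proof}
The last claim holds because $\xi$ is Lipschitz. Each circle in a coordinate direction meets $\{\xi<0\}$ in an arc, so shifting one coordinate at a time gives the upper bound on the measure.

For the lower bound, let $\alpha\in(0,\pi)$ solve $-2d\cos\alpha=\mu$. By reflection symmetry we may assume that all $q_j\geq0$. The point $(\alpha,\dots,\alpha)$ lies on the Fermi surface, and $\partial_j\xi\geq\sin\alpha$ for all $j$ in a fixed ball around it. For small $q$ and $k$ in the ball of half the radius, we get $\xi(k+q)-\xi(k)\geq|q|\sin\alpha$. Among these $k$, those with $\frac13\leq-\xi(k)/(|q|\sin\alpha)\leq\frac23$ have measure at least $c|q|$.

For the remaining $q$ it suffices, by continuity and compactness, to find one $k$ with $\xi(k)<0<\xi(k+q)$. If there were none, the set $\{\xi<0\}$ would be invariant under translation by $q$, up to null sets. But $\int_{\xi<0}\ex{\im k_j}=-E_0/(2d)\neq0$ for every $j$. So $\ex{\im q_j}=1$ for every $j$, which is excluded.
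\end{proof}

\subsection{Completing the Proof}\label{sec:end}
\emph{Infinite Hund coupling.} We apply \eqref{eq:pauliu} to $u=\vartheta_r(r\xi_--\xi_*/4)^{1/2}$ and to $u=\vartheta_r$. The first choice is smooth because $r\xi_-\geq\xi_*/2$ on the support of $\vartheta_r$. We find
\[
\int\xi_-\vartheta_r^2(1-\nu)\geq\frac{\xi_*}4F_r-C(Sr)^{-\gamma}\Kc\geq\frac{\xi_*}4|F_r|-C(Sr)^{-\gamma}\Kc.
\]
Sum over $r$ and insert the result into \eqref{eq:K}. With Proposition~\ref{prp:stiff} this gives
\[
K\geq c\Big(K_++\sum_r|F_r|\Big)-CS^{-\gamma}\Kc\geq(c-CS^{-\gamma})\Kc.
\]
Hence there is $S_0$ such that
\begin{equation}\label{eq:inf}
K\geq c\,\delta\qquad\text{for }S\geq S_0\text{ and every translation invariant }\omega\text{ with }\omega(P_0)=1.
\end{equation}

\emph{Finite Hund coupling.} Now let $\omega$ be any translation invariant state, and put $\kappa:=\omega(1-P_0)$. Choose an orthonormal basis $\{\varphi\}$ of the range of $1-P_x$ with definite fermion parities. For each $\varphi$ choose a unit vector $\varphi'$ of the same parity in the range of $P_x$. The Kraus operators $P_x$ and $|\varphi'\rangle\langle\varphi|$ are even, so they define a channel that leaves the observables of all other sites unchanged. Applying it at every site produces a translation invariant state $\omega'$ with $\omega'(P_0)=1$. Let $\delta':=\delta(\omega')$.

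Fix a bond $\langle x,y\rangle$, put $P:=P_xP_y$, and pick qubits $i$ at $x$ and $j$ at $y$. For every observable $O$ of the bond,
\begin{equation}\label{eq:channel}
|\omega'(O)-\omega(POP)|\leq2\kappa\|O\|,\qquad\omega'(O)\geq\omega(POP)\quad\text{if }O\geq0.
\end{equation}
It follows that $|\omega'(n_0)-\omega(n_0)|\leq C\kappa$ and $\delta(\omega)\leq2\delta'+C\kappa$.

Let $O$ be the hopping term of the bond, and let $O_1:=c_x^*p_{ei}c_x+c_y^*p_{ej}c_y\geq0$. Compressed to the symmetric subspace of the core qubits, $c_x^*p_{ei}c_x$ equals $\frac12n_x-S^{-1}\bS_x\cdot\mathbf{s}_x$. This is at least $1-P_x$ and vanishes on the range of $P_x$. Thus $O_1\geq1-P$ as a form on that subspace, and $O_1P=0$.

The operators $O$, $O_1$ and $p_{ij}$ act only on the electrons at $x,y$ and on the two qubits $i,j$. On this space of fixed dimension, the kernel of $O_1+p_{ij}$ is spanned by the rotations of vectors with all spins up. It is invariant under $O$. Therefore $OO_1O\leq C(O_1+p_{ij})$, with $C$ independent of $S$, and
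\begin{equation}\label{eq:leak}
\omega\big(PO(1-P)OP\big)\leq C\omega(Pp_{ij}P)\leq C\delta'.
\end{equation}
By \eqref{eq:channel}, \eqref{eq:leak} and Cauchy--Schwarz, $|\omega(O)-\omega'(O)|\leq C\kappa+C(\kappa\delta')^{1/2}$. Using \eqref{eq:inf} for $\omega'$, we obtain
\begin{equation}\label{eq:gc}
E(\omega)-\mu\,\omega(n_0)-(E_0-\mu\rho)\geq c\delta'+(JS-C)\kappa-C(\kappa\delta')^{1/2}\geq c\,\delta(\omega)+\frac{JS}2\kappa,
\end{equation}
provided $JS\geq\Delta_0$ with $\Delta_0$ large enough. For $\omega(n_0)=\rho$ this is \eqref{eq:main}.

\medskip

\emph{The ground states.} By \eqref{eq:main}, all mixtures of the $\omega_\bn$ are ground states. Conversely, let $\omega$ be a ground state. The left side of \eqref{eq:gc} is affine and non-negative, and it vanishes at $\omega$. So it vanishes on almost every ergodic component of $\omega$, and it suffices to identify these components.

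Each of them has $\kappa=\delta=0$. By \eqref{eq:h}, $\bS_0\cdot\bS_x$ then has expectation $S^2$ for all $x\neq0$. Averaging over $x$ and using ergodicity, we find that $\bS_0$ has expectation $S\bn$ for some unit vector $\bn$. Thus all core spins are fully polarized along $\bn$. Since $\kappa=0$, so are all electrons, and hence $\nu\leq1$. Now $K=0$ in \eqref{eq:K} forces $\nu=1(\xi<0)$ almost everywhere. A fermionic state whose one-particle density matrix is a projection is the corresponding Fock state. The component is therefore $\omega_\bn$, and the theorem is proved.\qed

\appendix
\section{Appendix: Double Exchange in a Hubbard Model}
The core spins and the Hund coupling can be generated by spin-independent hopping and on-site repulsion alone. We build each site from a small cluster, using the flat-band mechanism of Mielke and Tasaki \cite{Mielke,Tasaki92} inside the cluster. The resulting model has finite repulsion and dispersive bands, like the insulators of \cite{Tasaki95}, and a partially filled band, like the metals of \cite{TT07}.

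Fix $d\geq2$, $\rho\in(0,1)$ and $S\geq S_0$. Let $G$ be the set of pairs of integers $(a,b)$ with $0\leq a\leq b\leq2S$. Let $\mathcal{V}\subset\ell^2(G)$ be the $(2S+1)$-dimensional space of functions of the form $(a,b)\mapsto t_a+t_b$. It contains the constant function, which we call the conduction orbital. Let $\mathcal{V}_c$ be the orthogonal complement of the constants in $\mathcal{V}$; it is spanned by $2S$ core orbitals. We write $\Pi$ for orthogonal projections.

Consider the Hubbard model on $\Zbb^d\times G$ with on-site repulsion $U$ and the real, finite-range hopping matrix
\[
\varepsilon\otimes1+1\otimes\big(\Delta'\,\Pi_{\mathcal{V}^\perp}-\Delta\,\Pi_{\mathcal{V}_c}\big).
\]
Its bands are $\varepsilon(k)-\Delta$ (with multiplicity $2S$), $\varepsilon(k)$ (simple) and $\varepsilon(k)+\Delta'$.

\begin{cor}
There is $C_S<\infty$, depending on $d$, $\rho$ and $S$, with the following property. If $\Delta\geq C_S$ and $U,\Delta'\geq C_S\Delta$, then the ground states with $2S+\rho$ electrons per cell are exactly the mixtures of the fully polarized Fermi seas in which the lower bands are full and the middle band is filled up to $\mu$.
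\end{cor}
\begin{proof}
Up to a constant, the Hamiltonian of one cell is
\[
H_x=H^0_x+\Delta(2S-\mathcal{N}_c),\qquad H^0_x=\Delta'\mathcal{N}_\perp+U\sum_{z\in G}n_{z\up}n_{z\dn}\geq0,
\]
where $\mathcal{N}_c$ and $\mathcal{N}_\perp$ count the electrons in $\mathcal{V}_c$ and in $\mathcal{V}^\perp$. The kernel of $H^0_x$ consists of the states of electrons in $\mathcal{V}$ which are annihilated by all $c_\up(f_z)c_\dn(f_z)$, where $f_z:=\Pi_{\mathcal{V}}1_z$. The $f_{(a,a)}$ form a basis of $\mathcal{V}$, and $f_{(a,b)}=\frac12(f_{(a,a)}+f_{(b,b)})$. So the $f_z\otimes f_z$ span all symmetric tensors. Hence the kernel consists of the states without singlet pairs, i.\,e.\ those of maximal total spin.

This kernel is invariant under $\mathcal{N}_c$, and $\mathcal{N}_c\leq2S$ on it. On its complement $H_x\geq c_S\min(U,\Delta')-2S\Delta$ with some $c_S>0$. For large $C_S$ we get $H_x\geq\Delta(1-P_x)$, where $P_x$ projects on the vectors in the kernel of $H^0_x$ with $\mathcal{N}_c=2S$. In these vectors each core orbital holds one electron, whose spin serves as a qubit. The total spin is $S$ if the conduction orbital is empty and $S+\frac12$ if it is occupied. This is the one-site space of the model with $J=\infty$, and $H_x$ vanishes on it.

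The hopping $O$ between two cells is diagonal in the orbitals. With $P=P_xP_y$, only the conduction orbital contributes to $POP$, which is thus the double-exchange hopping. The kernel of $Pp_{ij}P$ in the range of $P$ is spanned by rotations of vectors with all spins up. On these the Pauli principle blocks the hopping of core electrons, so $(1-P)OP$ vanishes on that kernel. In finite dimension this implies \eqref{eq:leak}, with a constant depending on $S$. The remaining arguments of Section~\ref{sec:end} now apply, with $\Delta$ in place of $JS$ and with $n_0$ the number of electrons in a cell minus $2S$.
\end{proof}

\end{document}
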